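# Optimal k-independent hashing on the word RAM

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $t\le k\le u$ we construct $k$-independent hash functions on a universe of size $u$ that use $O(k(u/k)^{1/t})$ words and are evaluated in $O(t)$ time on the word RAM. This matches Siegel's 1989 cell-probe lower bound along the whole tradeoff, including linear space. It solves a problem posed by Christiani, Pagh and Thorup. The proof develops the analysis of mixed tabulation by Dahlgaard, Knudsen, Rotenberg and Thorup: count the dependent sets of keys, then destroy them with a derived key. We make dependent sets so rare that the derived key can be shorter than the original, which allows a recursion of geometrically decreasing cost.

## 1. Introduction

A random function is *$k$-independent* if its values on any $k$ distinct keys are independent and uniform. Siegel [13] proved that such a function on $[u]$, with word-sized values and stored in $s\ge 2k$ words, needs

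$$\Omega\left(\min\left\{k,\ \frac{\log(u/k)}{\log(s/k)}\right\}\right)$$

memory probes per evaluation. Random polynomials over a finite field attain the first term [16]. Christiani, Pagh and Thorup [3] posed the goal of attaining the second on the word RAM, that is, space $k(u/k)^{1/t}$ with time $O(t)$.

### Previous results

The known word-RAM bounds are as follows. Constant factors are omitted; see [3, Table 1] and [15].

| Source | Space (words) | Time | Restriction |
|---|---|---|---|
| Siegel [13] | $u^{1/t}$ | $O(t)^t$ | independence $u^{\Omega(1/t^2)}$ |
| Kedlaya–Umans [7] | $k^{1+\delta}\log^{1+o(1)}u$ | $\mathrm{polylog}(k)\log^{1+o(1)}u$ | constant $\delta>0$ |
| Thorup [15] | $k^{5t}+u^{1/t}$ | $t$ | |
| Christiani et al. [3] | $ku^{1/t}t^3$ | $t^2+t^3\log k/\log u$ | |
| Christiani et al. [3] | $k^2u^{1/t}t^2$ | $t\log t+t^2\log k/\log u$ | |
| Christiani et al. [3] | $ku^{1/t}t$ | $t\log t$ | $k=u^{O(1/t)}$ |
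| **This paper** | $k(u/k)^{1/t}$ | $t$ | $t\le k$ |

Larsen et al. [10] matched Siegel's bound in the cell-probe model, where computation is free, and left a word-RAM implementation open. Dodis, Lovett and Wichs [5] showed that with a linear-size seed it suffices to read $O(\log u)$ bits of it. Both of these optimal results are nonconstructive: they assume free access to an expander on the whole universe.

### The new result

We use the standard word RAM with $w$-bit words. Preprocessing can draw a random word in unit time.

**Theorem 1.** *Fix a constant $C$. Let $1\le t\le k\le u\le 2^w$ be integers and let $s=k(u/k)^{1/t}$. In time $O(s)$ one can sample tables of $O(s)$ words that define a family of functions $[u]\to\{0,1\}^w$, indexed by a seed of $O(s)$ words, such that:*

1. *every function in the family is evaluated in $O(t)$ worst-case time;*
2. *with probability at least $1-s^{-C}$ over the tables, a uniformly random seed gives an exactly $k$-independent function.*

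Three special cases, each subject to $t\le k$, show the improvement.

- Independence $u^{\Omega(1/t)}$ in space $O(u^{1/t})$ takes time $O(t)$ instead of $O(t\log t)$.
- For $u=k^{O(1)}$, space $O(k^{1+\delta})$ allows time $O(1/\delta)$. The previous bound, used for example in [8], was $O(1/\delta^3)$.
- For $k\ge\log u$, the optimal space of $O(k)$ words allows time $O(1+\log(u/k))$.

The proof also gives succinct expanders, the second problem studied in [3].

**Corollary 2.** *With the same space, preprocessing time and success probability, one can represent a bipartite graph with $u$ left vertices, left degree $O(t)$ and $O(ts)$ right vertices, in which every nonempty set of at most $k$ left vertices has a unique neighbor. The neighbors of a left vertex are listed in $O(t)$ time.*

As in [3, 15], the preprocessing is Monte Carlo, and its success guarantees independence on all sets of $k$ keys simultaneously. Our failure probability is polynomially small in $s$, whereas [3] obtains $1/u$. Ours is as good when $u=s^{O(1)}$. The hidden constants in Theorem 1 are very large, and we make no claim of practicality.

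### The idea and its sources

Dahlgaard, Knudsen, Rotenberg and Thorup [4] showed that mixed tabulation is likely to be fully random on one given set of keys. Their argument has two steps.

First, dependent tuples are rare. Under simple tabulation, the number of zero-sum tuples is about the square root of the number of all tuples.

Second, a random derived key destroys these dependencies. A failure yields an *obstruction*, cut off at its first dependency so that its derived keys are essentially independent. A union bound over obstructions finishes the proof.

We apply these steps to the whole universe. Suppose there are $u^{\delta\rho}$ dependent sets of size $\rho$. If every key in such a set shares its derived key with another, about $\rho/2$ equations hold. So a derived key of roughly $2\delta\log u+\log k$ bits should isolate a key in every dependent set. At the square-root exponent $\delta=1/2$ this gains nothing. We build a tabulation scheme with exponent $1/16$. The derived key is then shorter than the key, and a single recursive call on it suffices.

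Several other ingredients have known origins:

- Peeling is due to Siegel [13].
- Alternating between independence and expansion, and concatenating expanders coordinatewise, come from [3].
- The halving recursion resembles Spielman's codes [14].
- Combining short table entries by a resilient function [2] follows Ishai et al. [6].
- The counting argument uses ideas from block-source extraction [11] and the container method [1, 9, 12].

All the facts needed for Theorem 1 are proved below.

## 2. Layouts and tabulation

Logarithms are base 2. Until Section 4, and again in Section 5, let $k=2^\kappa$. Fix an integer $b\ge b_0$, where $b_0$ is a sufficiently large absolute constant, chosen after all other constants. Put

$$B=2000,\qquad m=\kappa+b,\qquad M=2^{m+Bb}.$$

The *excess* of a key length $n$ is $\Delta=n-\kappa$. All keys, addresses and hash values will have $O(w)$ bits.

A *layout* for $n$-bit keys has $N$ *slots* and an index set $\Pi$. It gives each key $x$ an address $a_{e,p}(x)\in[M]$ for every slot $e$ and every $p\in\Pi$. We say that $x$ *reads* the cells $(e,p,a_{e,p}(x))$.

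Let $X$ be a set of keys and let $x\in X$.

- A slot is *private* for $x$ in $X$ if $x$ reads a cell of that slot that no other key of $X$ reads.
- The key $x$ is *free* in $X$ if at least $N/2$ slots are private for it.
- The set $X$ is *closed* if it is nonempty and has no free key.

A layout with excess $\Delta$ is *good* if the following hold for every $\rho\le k$.

**(G1)** There are at most $2^{\Delta\rho/16}$ closed sets of size $\rho$.

**(G2)** There are none unless $\rho\ge8$ and $\Delta\rho\ge16m$.

**Proposition 3.** *For $\Delta\ge b$, one can sample a layout with $N=O(\Delta/b)$ and $|\Pi|=O(1)$ that is good with probability at least $1-2^{-m/(4B)}$. Its size in words and its sampling time are $O(2^b\Delta/b+m2^{m/2})$. All addresses of a key are computed in $O(\Delta/b)$ time.*

We prove this in Section 5. The next lemma turns a layout into a hash function.

**Lemma 4.** *Given a layout as in Proposition 3, one can sample an $O(N)$-bit string, the mixer, in time $O(N+2^{m/2})$. With probability at least $1-2^{-m/2}$ the mixer is valid, in the following sense.*

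*For every $r=O(w)$, it defines a function $H:\{0,1\}^n\to\{0,1\}^r$ with a uniform seed of $O(M(r+N))$ bits and evaluation time $O(N)$, such that*

**(F)** *if $x$ is free in $X$, then $H(x)$ is uniform and independent of $(H(y))_{y\in X\setminus\{x\}}$.*

We call $H$ a *tabulation function* on the layout.

*Proof.* The mixer is a random binary Toeplitz matrix $T$ with $N$ rows and $8N$ columns, eight columns per slot. Call it valid if the columns of any set of at least $N/2$ slots have rank $N$.

For a fixed nonzero row vector $v$, the vector $vT$ is uniform. A union bound over $v$ and over sets of slots shows that $T$ is invalid with probability at most $2^N2^N2^{-4N}=2^{-2N}$. This suffices if $N\ge m/4$. Otherwise, test validity by enumerating all $v$, and make up to $m$ attempts. This takes time $2^{m/4}\mathrm{poly}(m)=O(2^{m/2})$.

Let $\lambda=\lceil r/N\rceil$. The seed assigns a uniform $8\times\lambda$ bit matrix to every cell, stored in packed form. For a key $x$, XOR the $|\Pi|$ cells it reads in each slot, and stack the results into an $8N\times\lambda$ matrix $V$. Let $H(x)$ be the first $r$ bits of $TV$.

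The matrix $V$ occupies $O(1)$ words. Since $T$ is Toeplitz, $TV$ is obtained by XORing fewer than $9N$ shifted copies of $V$ and truncating. This takes $O(N)$ time.

If $x$ is free in $X$, choose in each private slot one cell that only $x$ reads, and condition on all other cells. This fixes $H$ on $X\setminus\{x\}$. The rows of $V$ in the private slots remain independent and uniform, so $TV$ is uniform. ∎

We will repeatedly use the *peeling principle*. A random function is $k$-independent if every nonempty set of at most $k$ keys contains a key whose value is uniform and independent of the values of the others. This follows by induction on the size of the set.

## 3. Two derived keys

Throughout this section, layouts are fixed and good, mixers are fixed and valid, and $n=\kappa+\Delta$ with $\Delta\ge b$.

The first derived key halves the excess.

**Lemma 5.** *Let $g$ be a tabulation function on a layout for $n$-bit keys, with $n'=\kappa+\lceil\Delta/2\rceil$ output bits. With probability at least $1-2^{1-m}$, every closed set $X$ with $|X|\le k$ contains a key whose $g$-value is unique in $X$.*

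*Proof.* An *obstruction* is a closed set $X$ with $|X|\le k$, together with a partition into parts of size at least two, with the following property. Every nonempty proper subset $X'\subset X$ contains a key that is free in $X'$, or a key that is *alone*, meaning that it is the only key of $X'$ in its part. This definition does not involve $g$.

If the conclusion fails, take an inclusion-minimal counterexample and partition it by $g$-value. This gives an obstruction on whose parts $g$ is constant.

Fix an obstruction with $\rho$ keys and $c\le\rho/2$ parts. We claim that

$$\Pr[g\text{ is constant on each part}]\le 2^{-n'(\rho-c-1)}.\tag{1}$$

Delete an arbitrary key. Then repeatedly delete a key that is alone if there is one, and otherwise a key that is free in the remaining set. Exactly $c$ keys are deleted when alone, namely the last key of each part. So $\rho-c-1$ keys are deleted while they are free and another key of their part remains.

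Expose the $g$-values in reverse order of deletion. By (F), each of these $\rho-c-1$ keys takes the value required by its part with conditional probability at most $2^{-n'}$. This proves (1).

A set of size $\rho\le k$ has at most $\binom\rho c c^{\rho-c}\le\binom\rho c\rho\,k^{\rho-c-1}$ partitions into $c$ parts. Also $k2^{-n'}\le2^{-\Delta/2}$. By (G2) we have $\rho\ge 8$, so $\rho-c-1\ge3\rho/8$. By (G1), obstructions of size $\rho$ therefore contribute probability at most

$$2^{\Delta\rho/16}\cdot2^\rho\rho\cdot2^{-3\Delta\rho/16}\le2^{-\Delta\rho/16},$$

using $\Delta\ge32$. By (G2), only sizes with $\Delta\rho\ge16m$ occur. The sum over these sizes is at most $2^{1-m}$. ∎

**Lemma 6.** *Fix $g$ satisfying the conclusion of Lemma 5. Let $H$ be a tabulation function on the same layout. Let $h'$ be a $k$-independent function on $n'$-bit keys, independent of $H$ and with the same output length. Then $f(x)=H(x)\oplus h'(g(x))$ is $k$-independent.*

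*Proof.* Let $1\le|X|\le k$. If some $x$ is free in $X$, condition on $h'$ and on the values of $H$ on $X\setminus\{x\}$. Otherwise $X$ is closed, so some $x\in X$ has a unique $g$-value. In that case condition on $H$ and on the values of $h'$ on $g(X\setminus\{x\})$.

In both cases $f$ is now fixed on $X\setminus\{x\}$, while $f(x)$ is uniform. Apply the peeling principle. ∎

Lemmas 5 and 6 already give a recursion with optimal time. However, carrying $w$-bit values through every level would cost an extra factor of about $\log t$ in space. To avoid this we compute only $\Delta$ bits and append them to the key, as in mixed tabulation. We write $x\cdot y$ for concatenation.

**Lemma 7.** *Let $f:\{0,1\}^n\to\{0,1\}^\Delta$ be $k$-independent, and take a layout for $(n+\Delta)$-bit keys. With probability at least $1-2^{1-m}$, the set $\{x\cdot f(x):x\in\{0,1\}^n\}$ contains no closed set of size at most $k$.*

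*For any such fixed $f$, and a tabulation function $H^*$ on this layout, the function $x\mapsto H^*(x\cdot f(x))$ is $k$-independent.*

*Proof.* The layout has excess $2\Delta$. So it has at most $2^{\Delta\rho/8}$ closed sets of size $\rho\le k$, and none unless $\Delta\rho\ge8m$. Each lies in the graph of $f$ with probability at most $2^{-\Delta\rho}$. Summing $2^{-7\Delta\rho/8}$ over these sizes proves the first statement. The second follows from (F) and the peeling principle. ∎

## 4. Proof of Theorem 1

Round $u$ and $k$ up to powers of two, $u=2^n$ and $k=2^\kappa$. This increases $s$ by at most a factor of two. Put

$$\Delta_0=n-\kappa,\qquad b=\max\left\{b_0,\ \left\lceil\frac{\Delta_0}{(B+1)t}\right\rceil\right\}.$$

Then

$$M=k2^{(B+1)b}=O(s),\qquad m\ge\frac{\log s}{B+1},\qquad \frac{\Delta_0}b\le(B+1)t.$$

Let $\Delta_{i+1}=\lceil\Delta_i/2\rceil$, and let $L$ be the first index with $\Delta_L\le2b$. Then $\sum_{i<L}\Delta_i=O(\Delta_0)$. Since $t\le k$, we also have $L\le\lceil\log((B+1)t)\rceil\le m$.

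**Construction.** Put $r_0=w$ and $r_{i+1}=\Delta_i$. We define functions $h_i:\{0,1\}^{\kappa+\Delta_i}\to\{0,1\}^{r_i}$.

The function $h_L$ is a fully random table, which is its own seed. For each $i<L$, sample two layouts with mixers, of excess $\Delta_i$ and $2\Delta_i$. On the first, take tabulation functions $g_i$ and $H_i$ with $\kappa+\Delta_{i+1}$ and $\Delta_i$ output bits. On the second, take a tabulation function $H_i^*$ with $r_i$ output bits. Set

$$f_i(x)=H_i(x)\oplus h_{i+1}(g_i(x)),\qquad h_i(x)=H_i^*(x\cdot f_i(x)).$$

The seed of $h_i$ is the seed of $H_i^*$.

All the $g_i$ use prefixes of one shared random string as their seeds. All other random choices are independent. The family in the theorem is $h_0$, and its tables consist of everything except the seed of $h_0$.

**Independence.** Suppose all layouts are good and all mixers valid. Each $g_i$ individually has a uniform seed, so Lemma 5 applies to it. A union bound over $i$ needs no independence between levels. Fix a shared string for which every $g_i$ satisfies the conclusion of Lemma 5.

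Now proceed from $i=L-1$ down to $0$. Suppose $h_{i+1}$ is $k$-independent over its seed. By Lemma 6, $f_i$ is $k$-independent over the seeds of $h_{i+1}$ and $H_i$. Draw and fix these two seeds. By Lemma 7, except with probability $2^{1-m}$, the function $h_i$ is $k$-independent over its own seed.

The total failure probability, including layouts and mixers, is at most

$$8L\,2^{-m/(4B)}\le2^{-m/(8B)}\le s^{-1/(8B(B+1))}.$$

The XOR of independent copies of the construction is $k$-independent as soon as one copy is. A constant number of copies therefore reduces the failure probability to $s^{-C}$.

**Time.** Level $i$ takes $O(\Delta_i/b)$ time and makes one recursive call. The total is $O(1+\Delta_0/b)=O(t)$.

**Space and preprocessing.** The seeds of $H_i$ and $H_i^*$ take $O(M(r_i+\Delta_i))$ bits, which sums to $O(Mw)$. The table $h_L$ and the shared string each take $O(Mw)$ bits. The layouts and mixers take

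$$O(t2^b+m^22^{m/2})=O(2^m)$$

words and sampling time, again because $t\le k$. The total space and preprocessing time are $O(M)=O(s)$. ∎

**Proof of Corollary 2.** Join $x$ to the cells read by $x\cdot f_0(x)$. By Lemma 7, every nonempty set of at most $k$ keys has a unique neighbor. If $L=0$, use the identity graph. To reduce the failure probability, take a constant number of copies with disjoint right sides. ∎

## 5. A layout with few closed sets

It remains to prove Proposition 3. We will show that a small sample of a closed set confines the whole set to a small collection of candidate keys.

### 5.1 Construction

Call the case $n\le1000m$ *short*, and the other case *long*. Put

$$\nu=\min\{n,1000m\},\qquad D=\nu-\kappa.$$

Then $\nu\ge m$ and $D\ge b$. In the short case $D=\Delta$. In the long case $\Delta\ge0.999n$ and $D\ge0.999\nu$.

Split a $\nu$-bit string $z$ into $B$ blocks $z_1,\dots,z_B$, of lengths $\ell_1,\dots,\ell_B$ that are as equal as possible. Thus $m/(2B)\le\ell_i\le m/2+1$.

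**The index set.** Write $|p|$ for the sum of the coordinates of a vector $p$. Let $d=\lfloor D/(4000B)\rfloor$, so that $d\ge D/(8000B)$. Let $Q$ be the set of vectors $q\in(d\mathbb Z)^B$ with $0\le q_i\le\ell_i$ and $|q|\ge\nu-2BD$. The set $\Pi$ consists of:

1. for each $q\in Q$, one integer vector $p$ with $0\le p\le q$ coordinatewise and $|p|=\min\{|q|,m\}$;
2. for each $i$ with $\ell_i\ge D$, the vector obtained from $(\ell_1,\dots,\ell_B)$ by subtracting $D$ from coordinate $i$.

Every $p\in\Pi$ satisfies $\nu-2BD\le|p|\le m$, and hence $0\le\ell_i-p_i\le2BD$. Likewise, each coordinate of a vector in $Q$ has at most $2BD/d+1$ possible values. So

$$|\Pi|\le P:=(16000B^2+1)^B+B.$$

Define the absolute constants

$$\eta=\frac1{128B},\qquad\alpha=\frac{\eta^P}4,\qquad\varepsilon=\frac{\eta\alpha^2}{3P^2},$$

and note that $B\varepsilon\le\alpha/4$. Put $J=\lceil48BD/(\varepsilon b)\rceil$.

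**Block maps.** For each block $i$, each $p\in\Pi$ and each $j\in[J]$, define a map $E_{i,p,j}$ on $\{0,1\}^{\ell_i}$. It is the identity if $p_i+b\ge\ell_i$. Otherwise it is an independent random table with $(p_i+b)$-bit entries. We require that for all $i$ and $p$,

$$\sum_{j=1}^J|E_{i,p,j}(Z)|\ge(1-\varepsilon)J|Z|\qquad\text{whenever }|Z|\le2^{p_i+1}.\tag{E}$$

This is trivial for identity maps. In the random case, fix a size $1\le\sigma\le2^{p_i+1}$ and put

$$y=p_i+b-\log\sigma\ge b-1,\qquad\beta=\ell_i-\log\sigma.$$

Then $y\le\beta\le y+2BD\le6BDy/b$, so $\varepsilon Jy/2\ge4\beta$.

For a fixed $Z$ of size $\sigma$, expose its $J\sigma$ table values one at a time. Each repeats an earlier value in the same table with probability at most $2^{-y}$. A violation of (E) needs more than $\varepsilon J\sigma$ repeats. Since $\varepsilon y\ge2$, this has probability at most

$$2^{J\sigma}2^{-y\varepsilon J\sigma}\le2^{-4\beta\sigma}.$$

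There are at most $(\mathrm e2^\beta)^\sigma\le2^{2\beta\sigma}$ sets $Z$ of size $\sigma$. Moreover, $\beta\sigma\ge\sigma$ and $\beta\sigma\ge\beta+\log\sigma=\ell_i$. So size $\sigma$ contributes at most $2^{-\ell_i-\sigma}$. Altogether, (E) fails with probability at most $BP\,2^{-m/(2B)}$.

For $z\in\{0,1\}^\nu$ define the concatenation

$$A_{j,p}(z)=E_{1,p,j}(z_1)\cdots E_{B,p,j}(z_B).$$

It has at most $|p|+Bb\le\log M$ bits.

**Groups.** We encode a key $x$ as $G$ strings $z^1(x),\dots,z^G(x)$ of $\nu$ bits, called its *groups*. For a parameter $K$, we require that

$$\text{distinct keys agree in fewer than }K\text{ groups}.\tag{C}$$

In the short case take $G=K=1$ and $z^1(x)=x$.

In the long case take $K=\lceil4n/\nu\rceil$ and $G=\lceil K/\varepsilon\rceil$. Then $K\le5n/\nu$ and $G\le6n/(\varepsilon\nu)\le n/100$. Compute all $G\nu=O(n)$ bits by simple tabulation: split $x$ into $b$-bit characters, look up each in its own random table, and XOR the results. The encodings of two distinct keys have a uniform XOR. Hence (C) fails with probability at most $2^{2n}2^G2^{-\nu K}\le2^{-n}$.

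**The layout.** The slots are the pairs $(\gamma,j)\in[G]\times[J]$, and

$$a_{(\gamma,j),p}(x)=A_{j,p}(z^\gamma(x)).$$

In both cases $N=GJ=O(\Delta/b)$, and all addresses are computed in $O(\Delta/b)$ time. The block maps take $O(m2^{m/2})$ words, since $J=O(m)$. The group encoding takes $O(2^b\Delta/b)$ words.

Properties (E) and (C) hold together with probability at least $1-2^{-m/(4B)}$. We assume both from now on, and show that the layout is good.

### 5.2 Distance and density

**Claim 8.** *For each $p\in\Pi$, two distinct keys have the same $p$-address in at most $3\varepsilon N$ slots.*

*Proof.* By (C), the keys agree in at most $\varepsilon G$ groups. In any other group they differ in some block. Applying (E) to the two values of that block shows that their addresses agree for at most $2\varepsilon J$ indices $j$. ∎

**Claim 9.** *Every closed set $X$ satisfies $|X|\ge2^{n-B\Delta}$ and $|X|\ge2^{\nu-BD}$.*

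*Proof.* In the long case both exponents are negative. In the short case the two statements coincide, and we argue as follows.

An *$i$-line* is a nonempty set consisting of all keys of $X$ that have given values outside block $i$. We show that every $i$-line has more than $2^{\ell_i-D}$ keys. This is clear if $\ell_i<D$.

Otherwise, suppose an $i$-line has $\sigma\le2^{\ell_i-D}$ keys. Let $Z$ be their values in block $i$, and let $p$ be the vector of type 2 for $i$. The $p$-addresses copy all other blocks unchanged. So keys on the line share $p$-addresses with no key of $X$ off the line.

For each $j$, at least $2|E_{i,p,j}(Z)|-\sigma$ elements of $Z$ have an image shared with no other element of $Z$. Summing over $j$ and using (E), some key on the line has at least $(1-2\varepsilon)J\ge N/2$ private slots. This contradicts the assumption that $X$ is closed.

Thus the first block takes at least $2^{\ell_1-D}$ values on $X$. After fixing any one of them, the bound on lines still holds in the remaining directions. By induction, $|X|\ge\prod_i2^{\ell_i-D}=2^{\nu-BD}$. ∎

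### 5.3 Large sets contain expanding trees

A *$p$-tree* is a nonempty subset of $\{0,1\}^\nu$ in which, for each $i$, every prefix of $i-1$ blocks that occurs has exactly $2^{p_i}$ continuations in block $i$. It has $2^{|p|}$ elements.

**Claim 10.** *Every $Y\subseteq\{0,1\}^\nu$ with $|Y|\ge2^{\nu-BD}$ contains, for some $p\in\Pi$, a $p$-tree of size at least $\min\{2^m,\ |Y|2^{-D/2000}\}$.*

*Proof.* Starting from $Y_B=Y$, we construct sets $Y_i$ of $i$-block prefixes. Each will have density at least $2^{-2BD}$ among all $i$-block strings.

Given $Y_i$, the *degree* of an $(i-1)$-block prefix is its number of extensions in $Y_i$. Prefixes of degree less than $2^{\ell_i-2BD-1}$ account for at most half of $Y_i$. Classify the remaining prefixes by which interval $[2^a,2^{a+d})$, for $a\in\{0,d,2d,\dots\}$, contains their degree.

At most $(2BD+1)/d+2$ classes are nonempty. This is bounded by an absolute constant, so it is at most $2^{d-1}$ for large $b_0$. Some class, with $a=q_i\le\ell_i$, therefore accounts for at least $2^{-d}|Y_i|$ elements. Let $Y_{i-1}$ be that class. Then

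$$|Y_{i-1}|\ge|Y_i|\,2^{-q_i-2d}.$$

The density falls by a factor of at most $2^{2d}$ per step, and by at most $2^{2Bd}\le2^{D/2000}$ in total. So the density condition is maintained.

Since $|Y_0|=1$, we obtain $2^{|q|}\ge|Y|2^{-D/2000}$. In particular $q\in Q$. Every element of $Y_{i-1}$ has at least $2^{q_i}$ extensions in $Y_i$. Hence $Y$ contains a $p$-tree for every integer vector $0\le p\le q$. Take the vector $p\in\Pi$ associated with $q$. ∎

**Claim 11.** *If $p\in\Pi$ and $S$ is a $p$-tree, then $\sum_j|A_{j,p}(S)|\ge(1-B\varepsilon)J|S|$.*

*Proof.* View $S$ as the leaves of its prefix tree, and fix $j$. At every node of depth $i-1$, keep one child for each value that $E_{i,p,j}$ takes on the children, and mark the other children.

By (E), the fraction of marked children of any node is at most $\varepsilon$ on average over $j$. All subtrees at a given depth have the same size. So, on average over $j$, at most a $B\varepsilon$ fraction of the root-to-leaf paths contain a mark.

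Two leaves with unmarked paths have different addresses, because the block map separates them at the first block where they differ. ∎

### 5.4 Small samples confine closed sets

A set $\Phi$ of keys *covers* a key $x$ if there are at least $\alpha N$ slots in which every cell read by $x$ is read by some key of $\Phi$. In particular, $\Phi$ covers its own elements.

**Claim 12.** *Let $\rho$ be a positive integer with $2^{\nu-BD}\le\rho\le k$. A set $\Phi$ of at most $\rho$ keys covers at most $\rho2^{\Delta/40}$ keys.*

*Proof.* For each group index $\gamma$, let $Y^\gamma$ be the set of $z\in\{0,1\}^\nu$ for which at least $\alpha J/2$ indices $j$ satisfy

$$A_{j,p}(z)\in A_{j,p}(z^\gamma(\Phi))\quad\text{for all }p\in\Pi.$$

We first show that

$$|Y^\gamma|\le\rho2^{D/1000}.\tag{2}$$

Otherwise, Claim 10 gives a $p$-tree $S\subseteq Y^\gamma$ with

$$|S|\ge\min\{2^m,\rho2^{D/2000}\}\ge\rho2^{b/2000}.$$

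Apply Claim 11, and count separately the addresses inside and outside $A_{j,p}(z^\gamma(\Phi))$:

$$(1-B\varepsilon)J|S|\le\sum_j|A_{j,p}(S)|\le J\rho+(1-\alpha/2)J|S|.$$

Since $B\varepsilon\le\alpha/4$, this gives $|S|\le4\rho/\alpha$. That is a contradiction for large $b_0$, so (2) holds.

If $x$ is covered, then by averaging $z^\gamma(x)\in Y^\gamma$ for at least $\alpha G/2$ indices $\gamma$. In the short case this means $x\in Y^1$, and (2) proves the claim.

In the long case $\alpha G/2\ge K$, and (2) gives $|Y^\gamma|\le2^{2m}$. By (C), any $K$ groups determine the key. So the number of covered keys is at most

$$2^G\,2^{2mK}\le2^{n/100+n/100}\le2^{\Delta/40}.\qquad∎$$

**Claim 13.** *Every closed set $X$ has a subset of size at most $2\eta|X|$ that covers all of $X$.*

*Proof.* Sample each key of $X$ independently with probability $\eta$. Fix $x\in X$. More than $N/2$ slots are not private for $x$. For each such slot $e$ and each $p\in\Pi$, fix in advance a *partner* in $X\setminus\{x\}$ that reads the cell $(e,p,a_{e,p}(x))$.

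Let $I_e$ indicate that all partners for slot $e$ are sampled, and put $W=\frac1N\sum_eI_e$, summing over the non-private slots. A slot has at most $P$ partners, so

$$\mathbb E W\ge\eta^P/2=2\alpha.$$

By Claim 8, any one key is a partner in at most $3\varepsilon PN$ slots. Each slot therefore shares a partner with at most $3\varepsilon P^2N$ slots, itself included. Indicators of slots with no common partner are independent. Hence $\operatorname{Var}W\le3\varepsilon P^2$, and Chebyshev's inequality gives

$$\Pr[x\text{ is not covered}]\le\Pr[W<\alpha]\le3\varepsilon P^2/\alpha^2=\eta.$$

Add all uncovered keys of $X$ to the sample. The resulting set covers $X$ and has expected size at most $2\eta|X|$. ∎

### 5.5 Proof of Proposition 3

Suppose there is a closed set of size $\rho\le k$. Then $\rho$ satisfies both lower bounds of Claim 9.

**(G2).** The covering subset in Claim 13 is nonempty, so $\rho\ge1/(2\eta)=64B\ge8$. If $n\le2B\Delta$, then $\Delta\rho\ge32n\ge16m$. Otherwise Claim 9 gives $\rho\ge2^{n/2}\ge2^{m/2}\ge16m$.

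**(G1).** Specify a closed set of size $\rho$ by first giving a covering subset $\Phi$ of size at most $2\eta\rho$, and then choosing $\rho$ of the keys that $\Phi$ covers.

By Claim 9, $2^n/\rho\le2^{B\Delta}$. So the number of choices for $\Phi$ is at most

$$\left(\frac{\mathrm e\,2^n}{2\eta\rho}\right)^{2\eta\rho}\le2^{2\eta B\Delta\rho}\left(\frac{\mathrm e}{2\eta}\right)^{2\eta\rho}\le2^{\Delta\rho/64}\,\mathrm e^\rho.$$

By Claim 12, the number of choices in the second step is at most $(\mathrm e\,2^{\Delta/40})^\rho$. The product is at most

$$\mathrm e^{2\rho}\,2^{(1/64+1/40)\Delta\rho}\le2^{\Delta\rho/16},$$

since $\Delta\ge b_0$ is large. This proves Proposition 3 and completes the proof of Theorem 1. ∎
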